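\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wT}{\widehat{T}}
\DeclareMathOperator{\Hom}{Hom}
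\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Characteristic varieties of projective groups]
{Alexander invariants, ball quotients and non-linear
characteristic varieties of projective groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The characteristic varieties of a smooth complex projective variety
are finite unions of torsion translates of subtori. We show that this
fails for the group homology of its fundamental group, in every degree
$k\ge 2$. Every finitely generated module over a rational Laurent
polynomial ring embeds, after adding variables, into the $k$-th
Alexander invariant of a projective group of type $F_\infty$.

Consequently, the jump loci of projective groups may involve arbitrary
hypersurfaces defined over $\Q$, and the monodromy theorem fails for
these groups. The examples are Dehn fillings of double covers of
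compact ball quotients, branched along orthogonal arrangements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $X$ be a connected $CW$-complex of finite type, with fundamental
group $\pi$. Its {\em characteristic varieties} are the algebraic sets
\[
\V^k_d(X)=\{\rho\in\Hom(\pi,\C^*)\mid \dim H_k(X;\C_\rho)\ge d\}\,.
\]
If $X$ is a smooth complex projective variety, each of them is a
finite union of torsion translates of subtori. This {\em structure
theorem} is due to Green--Lazarsfeld~\cite{GL}, Arapura~\cite{Ar} and
Simpson~\cite{S1}. It was extended to smooth quasi-projective
varieties by Budur--Wang~\cite{BW}, and to compact K\"ahler manifolds
by Wang~\cite{W2}.

The fundamental group of a smooth projective variety is called a
{\em projective group}. It has its own characteristic varieties,
$\V^k_d(\pi):=\V^k_d(K(\pi,1))$. Since $\V^1_d(\pi)=\V^1_d(X)$, the
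structure theorem gives a strong restriction on projective groups. In
this paper we consider the question whether this restriction extends
to higher degrees: {\em is $\V^k_d(\pi)$ a finite union of translated
subtori, when $\pi$ is projective and $k\ge2$?} We show that the
answer is negative, for every such $k$.

\subsection{Varieties and their classifying spaces}

For $k\ge2$, the loci $\V^k_d(X)$ depend on the space, and not only on
the group; see~\cite{Su} for a recent discussion. The structure theorem
answers our question positively when $K(\pi,1)$ may be chosen to be a
smooth quasi-projective variety. Dimca--Papadima--Suciu~\cite{DPS}
showed that such a choice is not always possible, by constructing
projective groups with infinitely generated homology. In another
direction, Simpson~\cite{S2} and Wang~\cite{W1} produced finite
complexes with non-linear higher jump loci and free abelian fundamental
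group. Their constructions obstruct the realization of homotopy types,
and leave the loci of the group linear. As far as we know, the question
was open in all degrees $k\ge2$.

The most delicate degree is $k=2$. For any coefficient module $M$ there
is Hopf's exact sequence
\begin{equation}
\label{eq:hopf}
\pi_2(X)\otimes_{\Z\pi}M\longrightarrow H_2(X;M)\longrightarrow
H_2(\pi;M)\longrightarrow 0\,.
\end{equation}
Hodge theory controls the middle term. To understand the last one, we
have to control {\em all} the spherical classes.

\subsection{Universality of Alexander invariants}

Set $\Lambda_n=\Q[t_1^{\pm1},\dots,t_n^{\pm1}]$. A homomorphism
$\nu:\pi\to\Z^n$ gives rise to the {\em Alexander invariants}
$H_k(\pi;\Lambda_n)$. Let $k\ge2$, and let $A$ be an {\em arbitrary}
finitely generated $\Lambda_r$--module. Our main result,
Theorem~\ref{thm:main}, provides a smooth projective surface with
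fundamental group $\pi$, and a homomorphism $\nu:\pi\to\Z^n$ with
finite cokernel, where $n\ge r$, such that
\begin{equation}
\label{eq:intro}
A\otimes_{\Lambda_r}\Lambda_n\hookrightarrow H_k(\pi;\Lambda_n)\,.
\end{equation}
The group $\pi$ is of type $F_\infty$, that is, it has a classifying
space with finite skeleta. Thus~\eqref{eq:intro} does not come from a
lack of finiteness.

\subsection{Non-linearity and monodromy}

In Corollary~\ref{cor:jump}, we deduce that any hypersurface of
$(\C^*)^r$ defined over $\Q$, multiplied by a torus, is a union of
components of the pull-back by $\nu$ of some $\V^k_d(\pi)$. For
$k\ge3$, one may take $d=1$. The hypersurface $t_1+t_2=3$ settles our
question; see Example~\ref{ex:line}.

The monodromy theorem of Budur--Liu--Wang~\cite{BLW} says that, on the
torsion part of the homology of an infinite cyclic cover of a compact
K\"ahler manifold, all eigenvalues of the deck transformation are roots
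of unity. By Corollary~\ref{cor:mono}, its analog for projective groups
fails as well, in all degrees $k\ge2$. In both corollaries the range
$k\ge2$ is optimal.

\subsection{Arrangements in the ball and Dehn filling}

We start from Hirzebruch's ball quotient~\cite{Hi}, which gives an
infinite orthogonal arrangement of complex lines in the ball. In
Sections~\ref{sec:ball} and~\ref{sec:arr}, we use its real structure
to extract a periodic subarrangement whose crossing graph contracts
onto a prescribed graph, and whose group is right-angled. In
Section~\ref{sec:fill}, we place this subarrangement in a compact ball
quotient, take a double cover, and resolve the nodes which correspond
to the contracted edges. The effect on the group is a Dehn filling, in
the sense of~\cite{DGO}, which confines the spherical classes to a
known region. In Section~\ref{sec:alex}, we show that the twisted
homology of this region injects, by reducing an equivariant chain
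complex modulo $2$.

Three results from the literature are essential: the existence of
branched covers, due to Stover--Toledo~\cite{ST}, the free product
theorem of Clay--Mangahas--Margalit~\cite{CMM}, and generic vanishing
over arbitrary fields, due to Bhatt--Schnell--Scholze~\cite{BSS}. They
are stated where needed. The idea of obtaining projective groups by
killing local groups of surface singularities is taken from
Bogomolov--Katzarkov~\cite{BK}.

\section{Mirrors and real planes}
\label{sec:ball}

\subsection{Hirzebruch's lattice}
\label{subsec:lattice}

Set $\mu=e^{2\pi i/5}$, $\OO=\Z[\mu]$ and $\tau=(1+\sqrt5)/2$. Let $h$
be the Hermitian form on $\OO^3$ with diagonal entries
$(1,1,-\tau^{-1})$. We identify the space of negative lines with the
unit ball $\B\subset\C^2$, and scale its invariant metric so that the
curvature is at most $-1$. Let $\Phi$ be the image in $PU(h)$ of
\[
\{g\in U(h,\OO)\mid g\equiv 1 \bmod (1-\mu)\}\,.
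\]
It is a cocompact arithmetic lattice of simple type. The quotient
$\B/\Phi$ is the quintic del Pezzo surface $\ol M_{0,5}$, and $\B$ is
its universal orbifold cover, for the weight $5$ on each of the ten
lines. See \cite{Hi}, \cite{DM} and \cite[Theorem 1]{YY}, or the
summary in~\cite[\S1]{Ro}.

The irreducible components of the preimages of the ten lines will be
called {\em mirrors}. Each mirror is the intersection of $\B$ with a
complex line, and has a normal vector in $\OO^3$. Two mirrors are
disjoint or cross orthogonally, and no point lies on three mirrors.
We fix a mirror $H_0$. Denote by $G(m)$ the principal congruence
subgroup of level $m$ in $SU(h,\OO)$.

\begin{lemma}
\label{lem:lattice}
Given $r\ge1$, there is $m_0$ such that $G_0:=G(m_0)$ and the
stabilizer $S$ of $H_0$ in $G_0$ have the following properties.
\begin{enumerate}
\item\label{a1} $G_0$ is a torsion-free subgroup of $\Phi$. An element
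of $G_0$ which preserves a mirror fixes its normal vector.
\item\label{a2} There is a subgroup $G_1\subset G_0$ of finite index,
which contains $S$ and has a retraction $q:G_1\to S$.
\item\label{a3} The Albanese map of $\B/G_1$ is finite.
\item\label{a4} There are $a_1,\dots,a_r\in S$ whose classes are the
first $r$ vectors of a basis of $H_1(G_1)/\mathrm{torsion}\cong\Z^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m_0$ divisible by $5$, and such that the compact curve $H_0/S$
has genus at least $r$.

Part~\eqref{a1}. No element of $G_0$ has a non-trivial root of unity
as an eigenvalue. The eigenvalue on an invariant normal line is an
algebraic integer with all conjugates of modulus one, so it equals $1$.

Part~\eqref{a2}. Each of the five forgetful maps
$\ol M_{0,5}\to\PP^1$ induces a homomorphism from $\Phi$ to the
triangle group $\Psi$ of type $(5,5,5)$. The image of $H_0$ is a
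section of one of these maps. The corresponding homomorphism $q_0$
sends $S$ isomorphically onto a subgroup of finite index of $\Psi$.
Take $G_1=G_0\cap q_0^{-1}(q_0(S))$.

Part~\eqref{a3}. We first check that $G_0\subset[\Phi,\Phi]$. Sending
$g$ to $(g-1)/(1-\mu)$ modulo $1-\mu$ defines a homomorphism from
$\Phi$ to the additive group $M_3(\F_5)/\text{scalars}$. It kills
$G_0$. If $h(v,v)$ is a unit, the map
$x\mapsto x+(\mu-1)h(x,v)h(v,v)^{-1}v$ defines an element of $\Phi$.
This applies to
\[
v=e_1,\quad e_2,\quad e_3,\quad e_1+e_3,\quad e_2+e_3,\quad
e_1+e_2+\tau e_3\,.
\]
The six matrices $vv^t$ are independent modulo $1-\mu$, so our
homomorphism has image of order at least $5^5$. Since
$\Phi_{\mathrm{ab}}=H_1(M_{0,5};\Z/5)$ has order $5^5$, the kernel is
$[\Phi,\Phi]$.

The five homomorphisms to $\Psi$ therefore send $G_0$ into
$[\Psi,\Psi]$, the group of the Fermat quintic curve. As
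$\ol M_{0,5}\to(\PP^1)^5$ is an embedding, $\B/G_1$ has a finite map
to the fifth power of this curve.

Part~\eqref{a4} holds because $H_1(S)$ is a direct summand of
$H_1(G_1)$.
\end{proof}

From now on, $r$, $G_0$, $G_1$ and $S$ are fixed, and $C:=H_0/S$.

\subsection{Real planes}

The lifts of complex conjugation on $\ol M_{0,5}$, together with
$\Phi$, form a discrete group of isometries $\Phi^\pm$. By a
{\em plane} we mean the fixed set $\Pi$ of an antiholomorphic
involution in $\Phi^\pm$. In suitable ball coordinates,
$\Pi=\B\cap\R^2$. Its ideal boundary $\partial\Pi\subset\partial\B$
will be called a {\em circle}.

Planes and mirrors are totally geodesic and form locally finite
families. Hence only finitely many of them have Euclidean diameter
larger than a given positive number.

\begin{lemma}
\label{lem:planes}
\begin{enumerate}
\item\label{b1} A mirror which meets a plane $\Pi$ meets it in a
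geodesic. Every point of $\partial\Pi$ lies in arbitrarily short open
arcs cut off by such geodesics.
\item\label{b2} Any two planes are joined by a finite chain of planes,
in which consecutive terms share a geodesic.
\item\label{b3} Distinct mirrors have no common ideal point.
\item\label{b4} Suppose that $\xi$ lies on two distinct circles. Then
there is a geodesic $\ell$ ending at $\xi$ such that
$\ol\Pi\cap\ol{\Pi'}=\ol\ell$, for any two distinct planes having
$\xi$ as an ideal point. There are mirrors orthogonal to $\ell$, at
points of $\ell$ tending to $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a real point, the map $\B\to\ol M_{0,5}$ has the local form
$(z,w)\mapsto(z^a,w^b)$, where $a,b\in\{1,5\}$ and the coordinates on
the target are real. The preimage of the real locus is the union of the
sets $\alpha\R\times\beta\R$, with $\alpha^a=\beta^b=1$, and these are
the germs of the planes.

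Part~\eqref{b1}. The first assertion follows from the local form. The
geodesics in question tile $\Pi$ by compact pentagons, which lift the
chambers of $\ol M_{0,5}(\R)$. A generic ray ending at a given ideal
point therefore crosses infinitely many mirrors. Their Euclidean
diameters tend to zero.

Part~\eqref{b2}. By the local form, the assertion holds for two planes
with a common point. So we must show that the union of all planes is
connected. Since $\ol M_{0,5}(\R)$ is connected, $\Phi$ permutes the
components of this union transitively. Take a generic real line in the
plane model of $\ol M_{0,5}$. By Zariski's theorem, the preimage in
$\B$ of its complex points is connected. This preimage is tiled by
lifts of the two hemispheres. The $1$--skeleton of the tiling is
connected, $\Phi$--invariant, and contained in the union of the planes.
Hence there is only one component.

Parts~\eqref{b3} and~\eqref{b4}. By cocompactness, elements of
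$\Phi^\pm$ which move a common point by less than a suitable constant
have a common fixed point. Rays ending at $\xi$ come arbitrarily close
to each other. So two elements whose fixed sets in $\B$ both have $\xi$
as an ideal point fix a common point, and hence a geodesic ending at
$\xi$. Distinct mirrors cannot share a geodesic, which
gives~\eqref{b3}.

For distinct planes $\Pi,\Pi'$ through $\xi$, we obtain a common
geodesic $\ell$, and $\ol\Pi\cap\ol{\Pi'}=\ol\ell$ since both are
totally geodesic. The product of the two involutions is a non-trivial
element of $\Phi$ fixing $\ell$. Thus $\ell$ lies in a mirror $H$,
which is determined by $\xi$, and $\ell=\Pi\cap H=\Pi'\cap H$. It
follows that $\ell$ is the same for all pairs of planes through $\xi$.
Finally, $\ell$ is a union of sides of pentagons of $\Pi$, and at each
of their vertices another mirror crosses $H$ orthogonally.
\end{proof}

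\subsection{Chains of small circles}

Call a point of $\partial\B$ {\em generic} if it lies on no circle.
Generic points are dense.

\begin{lemma}
\label{lem:route}
Every neighborhood of a generic point contains a circle. If
$\xi_1,\dots,\xi_s$ are generic points of a connected open set
$O\subset\partial\B$, then they have neighborhoods $O_1,\dots,O_s$
such that any circles $c_i\subset O_i$ lie in a connected finite union
of circles contained in $O$.
\end{lemma}

\begin{proof}
By cocompactness and Lemma~\ref{lem:planes}\eqref{b2}, there are
constants $b,b'$ with the following property. Every $x\in\B$ is within
hyperbolic distance $b$ of a plane, and any two planes within distance
$b+1$ of $x$ are joined by a chain of planes within distance $b'$
of~$x$.

Let $x$ tend to a generic point $\xi$. The planes within distance $b$
of $x$ eventually leave any given finite set of planes, so they shrink
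to $\xi$. This proves the first assertion.

For the second one, we may take $s=2$. Choose a connected open set
$O'\ni\xi_1,\xi_2$ and $\eta>0$ such that the Euclidean
$3\eta$--neighborhood of $O'$ in $\partial\B$ lies in $O$. Let $E$ be
the union of the closures of the finitely many planes of Euclidean
diameter at least $\eta$. Circles have codimension two in $\partial\B$,
so there is a path $\gamma\subset O'\setminus E$ from $\xi_1$ to
$\xi_2$.

Let $V$ be the trace on $\B$ of a small Euclidean neighborhood of
$\gamma$. It is connected. If the neighborhood is small enough, the
hyperbolic $b'$--neighborhood of $V$ misses $E$, and lies within
Euclidean distance $\eta$ of $\gamma$. If $O_1,O_2$ are small, the
planes bounded by $c_1,c_2$ meet $V$. Following a path in $V$ by steps
of hyperbolic length at most $1$, we join them by a chain of planes
which pass within distance $b'$ of $V$. These planes are not contained
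in $E$, so they have Euclidean diameter less than $\eta$. Their circles
lie in $O$, and consecutive circles meet.
\end{proof}

\section{Arrangements with right-angled groups}
\label{sec:arr}

Let $K$ be a finite flag complex, with a continuous map $K\to C$. Let
$L\to K$ be the induced covering with group $S$. It is again a flag
complex, possibly disconnected. We are going to encode $L$ by an
$S$--invariant set of mirrors.

\subsection{Walls}
\label{subsec:walls}

Let $H$ be a mirror meeting a plane $\Pi$. Let $I$ be one of the two
open arcs of $\partial\Pi$ cut off by $H$, and let $\eta\in I$. Choose
ball coordinates in which $\Pi=\B\cap\R^2$, $H=\{z_1=0\}$ and
$\eta=(1,0)$. The associated {\em wall} is the convex $3$--ball
\[
\beta(H,\eta)=\{z\in\ol\B\mid z_1\in[0,1]\}\,.
\]
It depends only on $H$ and $\eta$. It meets $\ol\Pi$ in the closed
half-plane with ideal boundary $\ol I$. Its {\em slices} $\{z_1=t\}$
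lie on lines defined over $\R$. Such a line meets $\ol\B$ in a round
disc, which has the real chord as a diameter. Consequently, for a fixed
plane $\Pi$, the wall is Euclidean small when $I$ is short.

Consider two walls $\beta,\beta'$ associated to the same plane $\Pi$,
with $\eta\notin I'$ and $\ol I\cup\ol{I'}\ne\partial\Pi$. They have no
common slice. Indeed, such a slice would cut off an arc contained in
$I$ and containing $\eta$, and also an arc contained in $I'$. By our
assumptions, these arcs can be neither equal nor complementary. Since a
non-real point lies on only one line defined over $\R$, we conclude
that
\begin{equation}
\label{eq:walls}
\beta\cap\beta'\subset\ol\Pi\,.
\end{equation}
Thus $\beta\cap\beta'$ is empty if $\ol I\cap\ol{I'}=\emptyset$. If
$I$ and $I'$ overlap without being nested, then $H$ crosses $H'$, and
$\beta\cap\beta'$ is a {\em quadrant} of $\ol\Pi$, with one side in $H$
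and one in $H'$. The two walls are transverse along its interior,
because their slices have different directions.

\begin{proposition}
\label{prop:arr}
There is a set of mirrors $\A$, on which $S$ acts freely with finitely
many orbits, and an equivariant family of walls
$\{\beta_H\}_{H\in\A}$ disjoint from $\ol H_0$, with the following
properties. Let $\Delta$ be the graph with vertex set $\A$, whose edges
are the crossing pairs.
\begin{enumerate}
\item\label{c1} $\Delta$ has no triangles. There is an equivariant
simplicial surjection $\Delta\to L^{(1)}$, such that the preimage of
each vertex is connected.
\item\label{c2} The walls of two mirrors which do not cross are
disjoint. The walls of two crossing mirrors meet in a quadrant, as in
\S\ref{subsec:walls}.
\item\label{c3} Each $H\in\A$ has a point which lies in none of the
quadrants of $\beta_H$, but lies in all the planes of these quadrants.
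\end{enumerate}
\end{proposition}

\begin{proof}
The group $S$ acts freely, properly and cocompactly on
$\ol\B\setminus\partial H_0$. Set
$\Omega=\partial\B\setminus\partial H_0$. The $3$--manifold $\Omega/S$
is a circle bundle over $C$. Lift the map $K^{(1)}\to C$ to
$\Omega/S$, and put it in general position. This gives an equivariant
embedding $L^{(1)}\subset\Omega$. All the choices below are made
equivariantly, and involve finitely many orbits.

{\em A graph made of arcs of circles.} By thickening $L^{(1)}$, we get
a locally finite family of connected, relatively compact open sets
$O_v,O_e\subset\Omega$, indexed by the vertices and edges of $L$. We
arrange that the $O_v$ are pairwise disjoint, that the $O_e$ are
pairwise disjoint, and that $O_v$ meets $O_e$ exactly when $v\in e$.

For $v\in e$, choose a generic point of $O_v\cap O_e$, and a very small
circle $c_{v,e}$ near it. Lemma~\ref{lem:route} gives connected finite
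unions of circles $\Theta_v\subset O_v$ and $\Theta_e\subset O_e$,
with $c_{v,e}\subset\Theta_v\cap\Theta_e$. For $e=\{v,w\}$, choose a
simple arc $\alpha_e\subset\Theta_e$ from $\Theta_v$ to $\Theta_w$,
whose interior misses both. Set
\[
\Theta=\bigcup_v\Theta_v\cup\bigcup_e\alpha_e\,.
\]
We regard $\Theta$ as a graph, whose vertices are its points lying on
two of the chosen circles. By Lemma~\ref{lem:planes}\eqref{b4}, two
circles which meet have exactly two common points. So $\Theta$ is
locally finite, and each edge is an arc of a circle with distinct ends.

{\em Mirrors at the vertices.} For a vertex $\xi$ of $\Theta$, take a
mirror $H_\xi$ orthogonal to the geodesic $\ell$ from
Lemma~\ref{lem:planes}\eqref{b4}, with the wall $\beta(H_\xi,\xi)$.
This wall is associated to every plane through $\xi$. We take these
walls so small that they are pairwise disjoint, miss $\ol H_0$, and
meet $\Theta$ only in short initial segments of the edges at $\xi$.

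{\em Mirrors along the edges.} Let $\sigma\subset\partial\Pi$ be an
edge of $\Theta$. Remove from it the two open arcs cut off by the
mirrors at its ends. The remaining compact arcs $\sigma^0$ are pairwise
disjoint. Using Lemma~\ref{lem:planes}\eqref{b1}, cover $\sigma^0$ by
very short open arcs which meet it and are cut off by mirrors. Add the
two end arcs, and pass to a minimal subcover $I_0,\dots,I_{s+1}$ of
$\sigma$, listed in order. Here $I_0$ and $I_{s+1}$ are the end arcs,
and $s\ge1$.

Consecutive arcs overlap and are not nested. Non-consecutive arcs are
disjoint, and so are their closures, by
Lemma~\ref{lem:planes}\eqref{b3}. For $1\le j\le s$, choose
$\eta_j\in I_j$ outside the other arcs, and give the mirror $H_j$ which
cuts off $I_j$ the wall $\beta(H_j,\eta_j)$. If the arcs are short
enough, these walls miss $\ol H_0$, the walls chosen along the other
edges, the walls at the vertices outside $\sigma$, and the points
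$\ell\cap H_\xi$.

Let $\A$ be the set of all mirrors chosen in the last two steps. Then
\eqref{eq:walls} gives Part~\eqref{c2}, and shows that $\Delta$ is
obtained from $\Theta$ by subdividing each edge at least once. Orient
the edges of $L$ equivariantly. Send the vertices of $\Delta$ lying on
$\Theta_v$ to $v$, and those interior to $\alpha_e$ to the initial
vertex of $e$. This gives Part~\eqref{c1}.

For Part~\eqref{c3}, use the point $\ell\cap H_\xi$ when $H=H_\xi$.
When $H=H_j$, the closed half-planes of its two neighbors are disjoint,
and neither contains the geodesic $H_j\cap\Pi$. So they do not cover
this geodesic.
\end{proof}

\subsection{The group of the arrangement}
\label{subsec:group}

For a flag complex $\Sigma$, denote by $W_\Sigma$ the right-angled
Coxeter group. It has an involution for each vertex, and a commutation
relation for each edge.

\begin{proposition}
\label{prop:group}
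The orbifold fundamental group of $\B/S$, with weight $2$ along the
mirrors of $\A$, is $W_\Delta\rtimes S$. The generator $x_H$ is a
meridian of $H$, and $S$ acts by permuting the generators. The local
group at $H\cap H'$ is $\langle x_H,x_{H'}\rangle$, up to conjugacy.
\end{proposition}

\begin{proof}
We use the following remark. Let $Q$ be a properly embedded submanifold
with boundary in a manifold $M$, of positive codimension. If
$\partial Q\to Q$ is a homotopy equivalence, then so is
$M\setminus Q\to M$. Indeed, a deleted tubular neighborhood of $Q$ has
the homotopy type of the union of the normal sphere bundle over $Q$
with the normal disc bundle over $\partial Q$. This union is equivalent
to $\partial Q$, hence to the full neighborhood.

Apply the remark first to the traces on $\B$ of the quadrants, which
are pairwise disjoint (their corners may be smoothed). In the
complement of the quadrants, the walls give disjoint properly embedded
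submanifolds $\beta_H^\circ$. Both $\beta^\circ_H$ and its boundary are
star-shaped about the point from Proposition~\ref{prop:arr}\eqref{c3}.
A second application of the remark shows that
\[
B^\circ:=\B\setminus\bigcup_{H\in\A}\beta_H
\quad\text{is contractible.}
\]

Now stratify $\B\setminus\bigcup_{H\in\A}H$ by the walls. The open
stratum is $B^\circ$. The strata of codimension one are the interiors
of the $\beta_H^\circ$, which are connected and two-sided. The
remaining strata are the open quadrants, along which two walls cross
transversely. By van Kampen's theorem, the fundamental group has one
generator $x_H$ for each wall, and one relation $[x_H,x_{H'}]=1$ for
each quadrant. Near $H\cap H'$ the walls are two transverse
half-hypersurfaces, so $x_H$ and $x_{H'}$ generate the local group.

Finally, $B^\circ/S$ gives a splitting of the extension by $S$, for
which $S$ permutes the generators. It remains to impose $x_H^2=1$.
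\end{proof}

The map $\Delta\to L^{(1)}$ induces an epimorphism
\[
W_\Delta\rtimes S\longrightarrow W_L\rtimes S\,.
\]
Denote its kernel by $N$. By Proposition~\ref{prop:arr}\eqref{c1}, $N$
is the normal closure of the products $x_Hx_{H'}$, taken over the edges
of $\Delta$ which are collapsed to vertices. Such edges exist, so
$N\ne1$. Both groups have a {\em sign character} $\eps$, equal to $-1$
on the Coxeter generators and trivial on $S$. For a module $M$, we
write $M_\eps$ for its twist by $\eps$.

\begin{lemma}
\label{lem:cox}
Let $S'\subset S$ have finite index, let $M$ be a $\Q S'$--module, and
let $\Sigma$ be $\Delta$ or $L$. Then $W_\Sigma\rtimes S'$ is of type
$F_\infty$, and
\begin{align*}
H_*(W_\Sigma\rtimes S';M)&=H_*(S';M)\,,\\
H_*(W_\Sigma\rtimes S';M_\eps)&=H_*(H_0/S',\Sigma/S';M)\,.
\end{align*}
The last term is the relative homology of the classifying map
$\Sigma/S'\to H_0/S'$.
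\end{lemma}

\begin{proof}
The group acts on the contractible Davis complex of $W_\Sigma$; see
\cite[Ch.~7--8]{Da}. There are finitely many orbits of cells, and the
stabilizers are finite or conjugate to $S'$. This gives the finiteness
assertion, by~\cite{Br}.

The cone on $\Sigma$ is an $S'$--invariant strict fundamental domain
for $W_\Sigma$. Its cells have finite stabilizers in $W_\Sigma$. These
contain a generator when the cell lies in $\Sigma$, and are trivial
otherwise. So the rational chains of the Davis complex form a
projective $\Q W_\Sigma$--resolution of $\Q$. Their coinvariants are
the chains of the cone, and their $\eps$--twisted coinvariants are the
chains of the cone relative to $\Sigma$. Taking hyperhomology over $S'$
gives the two formulas.
\end{proof}

\section{Compact orbifolds and Dehn filling}
\label{sec:fill}

\subsection{Tubes}
\label{subsec:tubes}

We use the following result of Allcock~\cite{Al}. A branched cover of a
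Riemannian manifold along mutually orthogonal totally geodesic
submanifolds of codimension two, which is locally a product of cyclic
covers, keeps the upper curvature bound of the base. Let
$\XX_0\to\B$ be the universal orbifold cover, for the weight $2$ along
$\A$. By Allcock's result and the Cartan--Hadamard theorem~\cite{BH},
it is a $\mathrm{CAT}(-1)$ space. The group $W_\Delta\rtimes S$ acts on
it by isometries.

Denote by $\delta$ the distance to $H_0$ in $\B$, as well as its
pull-back to $\XX_0$. Set $T_R=\{\delta\le R\}\subset\B$, and let
$\wT_R$ be its preimage in $\XX_0$. Fix $R_0$ such that the interior
of $T_{R_0}$ meets all mirrors of $\A$ and contains all their crossing
points. On each of these mirrors, $\delta$ is convex and proper, so it
has no critical values $R\ge R_0$. For such $R$, the sets $H\cap T_R$
are discs, and $\wT_R$ is an equivariant deformation retract of
$\XX_0$. In particular, $\wT_R$ is contractible, and is the universal
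orbifold cover of $T_R$. It need not be convex, but it satisfies the
following.

\begin{lemma}
\label{lem:tube}
\begin{enumerate}
\item\label{d1} Given $b>0$, there is $R$ such that $d(x,gx)\ge b$,
whenever $x\in\XX_0$, $\delta(x)\ge R$ and $1\ne g\in N$.
\item\label{d2} There is $c>0$ such that, for all large $R$, every
geodesic of $\XX_0$ with ends in $\wT_R$ lies in $\wT_{R+c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closures of the mirrors of $\A$ form a locally finite family in
$\ol\B\setminus\partial H_0$, with disjoint ideal boundaries. By
cocompactness, a ball of given radius which is far enough from $H_0$
meets at most one of them. The stabilizer in $W_\Delta$ of a component
of its preimage is then trivial, or generated by a conjugate of some
$x_H$. Since $\eps$ is trivial on $N$, this proves Part~\eqref{d1}.

Part~\eqref{d2}. Write $O(1)$ for quantities bounded in terms of $\A$
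alone, and $\bar y$ for the image in $\B$ of $y\in\XX_0$. Fix $c$, and
let $R$ be large with respect to $c$. Suppose that the maximum of
$\delta$ on a geodesic with ends in $\wT_R$ is attained at $x$, with
$\delta(x)>R+c$. Then $x$ is the midpoint of a subsegment $\gamma$ of
length $2c$. Along a geodesic of $\B$, the function $\delta$ has no
positive interior maximum. So $\gamma$ contains a point $z$ lying over
some $H\in\A$. The closed ball of radius $2c$ about $z$ contains
$\gamma$, and is a double cover of a ball in $\B$, branched only along
$H$.

Choose points $o_H\in H$ equivariantly. The orthogonal projection to
$H_0$ sends $H$ to a bounded set, and contracts exponentially far from
$H_0$. Hence $\delta(y)=d(\bar y,o_H)+O(1)$, for $y\in\gamma$. Let
$\bar w$ be the point of the segment $[\bar z,o_H]\subset H$ at
distance $2c$ from $\bar z$. Since triangles are thin,
\[
d(\bar y,o_H)=d(\bar y,\bar w)+d(\bar w,o_H)+O(1)\,.
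\]
The point $\bar w$ has a single preimage $w$ in our ball, and therefore
$d(\bar y,\bar w)=d(y,w)$. So $\delta-d(\cdot,w)$ is constant on
$\gamma$, up to $O(1)$. As $\XX_0$ is $\mathrm{CAT}(-1)$, one end $y$
of $\gamma$ satisfies $d(y,w)\ge d(x,w)+c-O(1)$. If $c$ was chosen
large enough, this contradicts the maximality of $\delta(x)$.
\end{proof}

\subsection{Embedding a tube in a compact orbifold}

Stover and Toledo proved the following; see \cite[Theorem 1.2 and
\S2.3]{ST}. Let $Y$ be a smooth compact quotient of $\B$ by a
congruence arithmetic lattice of simple type, and let
$\phi\in H^2(Y;\Z)$ lie in the span of the classes of totally geodesic
divisors. Then the reduction of $\phi$ modulo $2$ vanishes on some
finite unramified cover of $Y$. We combine this with a congruence
argument, of the kind used to separate hyperplane stabilizers
in~\cite{BHW}.

\begin{proposition}
\label{prop:compact}
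Given $R_1\ge R_0$, there are a subgroup $G\subset G_1$ of finite index
and a reduced divisor $D$ on $Y:=\B/G$, which is a union of images of
mirrors, with the following properties. Set $S'=S\cap G$, and let
$\Gamma$ be the orbifold fundamental group of $Y$, with weight $2$
along $D$.
\begin{enumerate}
\item\label{e1} $T_{R_1}/S'$ embeds in $Y$. The mirrors lying over $D$
which meet $T_{R_1}$ are exactly those of $\A$.
\item\label{e2} There is a character $\eps:\Gamma\to\{\pm1\}$, equal to
$-1$ on all meridians, which pulls back to the sign character of
$W_\Delta\rtimes S'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m$ run through the multiples of $m_0$. We claim that
\begin{equation}
\label{eq:sep}
\bigcap_m S\,G(m)\cdot H=S\cdot H\,,\quad\text{for}\quad
H\in\A\cup\{H_0\}\,,
\end{equation}
as sets of mirrors. Let $u,v\in\OO^3$ be normal vectors of $H$ and
$H_0$. Suppose that $gH$ belongs to the left-hand side, with
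$g\in G_0$. By Lemma~\ref{lem:lattice}\eqref{a1}, for each $m$ there is
$s_m\in S$ such that $gu\equiv s_mu \bmod m$. If $H=H_0$, this gives
$gu=u$.

Otherwise, $u$ and $v$ span a non-degenerate subspace, because $H$ and
$H_0$ have no common ideal point. The congruences imply that
$h(gu,v)=h(u,v)$. By Witt's theorem, there is $s\in SU(h,\Q(\mu))$ with
$sv=v$ and $su=gu$. Define the cross product by
$h(x,v\times u)=\det(v,u,x)$. It is integral and
$SU(h)$--equivariant. So $s$ and $s_m$ agree modulo $m$ on the three
vectors $v$, $u$ and $v\times u$. These span a submodule of finite
index $j$ in $\OO^3$. Taking $m=jm_0$, we find that $s$ is integral and
congruent to $s_m$ modulo $m_0$. Hence $s\in S$, which
proves~\eqref{eq:sep}.

The mirrors within distance $2R_1$ of $H_0$ fall into finitely many
$S$--orbits. By~\eqref{eq:sep}, for suitable $m$, Part~\eqref{e1} holds
for the congruence group $G_2=S\,G(m)$ and for the image of $\A$ in
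$\B/G_2$. It continues to hold in finite covers, when we pull back the
divisor.

By the theorem of Stover--Toledo, the class of this divisor vanishes
modulo $2$ on a subgroup $G_3\subset G_1\cap G_2$ of finite index. So
the corresponding orbifold group has a character $\eps$ equal to $-1$
on all meridians. Restrict $\eps$ to the factor $S\cap G_3$ of
$W_\Delta\rtimes(S\cap G_3)$, and let $S'$ be the kernel. Then
$G=G_3\cap q^{-1}(S')$ has the required properties.
\end{proof}

\subsection{The filling}
\label{subsec:filling}

With the above notation, set
\[
P=W_\Delta\rtimes S'\,,\qquad \ol P=P/N=W_L\rtimes S'\,,\qquad
\ol\Gamma=\Gamma/\NN\,,
\]
where $\NN$ is the normal closure of the image of $N$ in $\Gamma$.

We recall the theorem of Clay--Mangahas--Margalit. Suppose that a group
permutes isometrically a family of metric spaces $\{A_j\}_{j\in J}$,
and preserves a system of non-empty subsets $p_j(i)\subset A_j$, for
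$i\ne j$. Set $d_j(i,l)=\diam(p_j(i)\cup p_j(l))$. Assume that, for
some $\theta>0$:
\begin{itemize}
\item[(i)] $d_j(i,i)\le\theta$;
\item[(ii)] $d_j(i,l)>\theta$ implies $d_i(j,l)\le\theta$;
\item[(iii)] for given $i,l$, only finitely many $j$ satisfy
$d_j(i,l)>\theta$.
\end{itemize}
Let $\{N_j\}$ be an equivariant family of subgroups of the stabilizers.
Assume that $d_j(i,gi)\ge\lambda\theta$, for $i\ne j$ and
$1\ne g\in N_j$, where $\lambda$ is a sufficiently large absolute
constant. Then the group generated by all the $N_j$ is the free product
of the $N_j$, with $j$ running through a suitable set of
representatives of its orbits on $J$. See \cite[Theorem 1.6 and
Proposition 4.1]{CMM}, and \cite[\S1 and \S2.3]{BD} for the linear
dependence on $\theta$.

\begin{theorem}
\label{thm:fill}
If $R_1$ is large enough, then $P\to\Gamma$ is injective, and
\begin{equation}
\label{eq:push}
\begin{CD}
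K(P,1) @>>> K(\Gamma,1)\\
@VVV @VVV\\
K(\ol P,1) @>>> K(\ol\Gamma,1)
\end{CD}
\end{equation}
is a homotopy pushout. In particular, $\ol\Gamma$ is of type
$F_\infty$.
\end{theorem}

\begin{proof}
Take $c$ from Lemma~\ref{lem:tube}\eqref{d2}. Thinness of triangles
gives a constant $\theta_0$, depending only on $c$, with the following
property. Let $A_j$ be a closed $c$--quasiconvex subset of a proper
$\mathrm{CAT}(-1)$ space. If $x',y'\in A_j$ are nearest points to
$x,y$, then
\begin{equation}
\label{eq:proj}
d(x',y')>\theta_0\quad\Longrightarrow\quad
d([x,y],A_j)\le\theta_0\,.
\end{equation}
Set $\theta=3\theta_0$. Choose $R\ge R_0$ so that both parts of
Lemma~\ref{lem:tube} hold, with $b=\lambda\theta$. Let
$R_1>R+c+2\theta_0$.

The universal cover $\XX$ of the orbifold $Y$ is a proper
$\mathrm{CAT}(-1)$ space, as in \S\ref{subsec:tubes}. By
Proposition~\ref{prop:compact}\eqref{e1}, there is a $P$--equivariant
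map $\wT_{R_1}\to\XX$, which is a local isometry on the interior. It
takes geodesics with ends in $\wT_R$ to local geodesics, hence to
geodesics. So it embeds $\wT_R$ isometrically, onto a $c$--quasiconvex
component of the preimage of $T_R/S'$. It follows that $P$ embeds in
$\Gamma$, as the stabilizer of this component.

Let $\{A_j\}_{j\in\Gamma/P}$ be the family of all these components.
Each component of the preimage of $T_{R_1}/S'$ contains exactly one of
them, so their mutual distances exceed $c+2\theta_0$. Let $p_j(i)$ be
the set of points of $A_j$ which are nearest to some point of $A_i$.
By~\eqref{eq:proj}, $\diam p_j(i)\le\theta_0$, which gives (i).

If $d_j(i,l)>3\theta_0$, then every geodesic from $A_i$ to $A_l$ passes
within distance $\theta_0$ of $A_j$. This gives (iii), by local
finiteness. To get (ii), choose $y\in A_l$, a nearest point $x\in A_i$
to $y$, and $z\in[x,y]$ with $d(z,A_j)\le\theta_0$. Then $x$ is also
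nearest to $z$. A shortest segment from $z$ to $A_j$ stays at distance
more than $\theta_0$ from $A_i$. By~\eqref{eq:proj}, the point
$x\in p_i(l)$ is within distance $\theta_0$ of $p_i(j)$. Hence
$d_i(j,l)\le3\theta_0$.

Let $N_j$ be the conjugate of $N$ which corresponds to $A_j$. The
points of $p_j(i)$ lie on the frontier of $A_j$, where $\delta=R$. By
Lemma~\ref{lem:tube}\eqref{d1}, $d_j(i,gi)\ge\lambda\theta$ for
$1\ne g\in N_j$. We conclude that
\begin{equation}
\label{eq:free}
\NN=\mathop{\ast}_{j\in J_0}N_j\,,
\end{equation}
where $J_0$ is a set of representatives of $\NN\backslash\Gamma/P$.

The passage from~\eqref{eq:free} to~\eqref{eq:push} is the usual
Cohen--Lyndon argument; compare~\cite{PeS}. A non-trivial free factor
is its own normalizer, so $\NN\cap P=N$ and $\ol P$ embeds in
$\ol\Gamma$. The homotopy pushout has fundamental group $\ol\Gamma$.
Its universal cover is obtained from $K(\NN,1)$ by attaching a cone on
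$K(N_j,1)$, for each $j\in J_0$. By~\eqref{eq:free}, this cover is
acyclic, hence contractible.

Finally, $\Gamma$ is hyperbolic, so it is of type $F_\infty$. So are
$P$ and $\ol P$, by Lemma~\ref{lem:cox}.
\end{proof}

We fix $R_1$ as in Theorem~\ref{thm:fill}. The character $\eps$
descends to $\ol\Gamma$, and we set
\[
\pi:=\ker\{\eps:\ol\Gamma\to\{\pm1\}\}\,.
\]
This group is of type $F_\infty$. It maps onto $G$, since the meridians
are odd and die in $G$. The next proof follows the method
of~\cite[\S2]{BK}.

\begin{proposition}
\label{prop:proj}
The group $\pi$ is the fundamental group of a smooth complex projective
surface.
\end{proposition}

\begin{proof}
Let $Z\to Y$ be the double cover defined by $\eps$. It is a normal
projective surface, with an ordinary node over each double point of
$D$, and $\pi_1(Z_{\mathrm{reg}})$ is the kernel of $\eps$ in $\Gamma$.
The local group of the node over $H\cap H'$ is generated by
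$x_Hx_{H'}$. This element commutes with the odd element $x_H$, so it
has the same conjugates in $\ker\eps$ as in $\Gamma$. Resolve the nodes
which come from the collapsed edges of $\Delta$, and call the result
$Z'$. Then $\pi=\pi_1(Z'_{\mathrm{reg}})$.

Let $Q\to Z'$ be the relative $\mathrm{Proj}$ of the algebra of
reflexive symmetric powers of $\Omega^1_{Z'}\oplus\mathcal O_{Z'}$. It
is a projective fourfold, and a $\PP^2$--bundle over
$Z'_{\mathrm{reg}}$. Over a neighborhood of a node, it is modeled on
the quotient of $\C^2\times\PP(\C^2\oplus\C)$ by the involution
$(z,[v:w])\mapsto(-z,[-v:w])$. So the singular locus of $Q$ has
dimension at most one. The fibers over the nodes have codimension two,
whence $\pi_1(Q_{\mathrm{reg}})=\pi$.

A general linear section $X\subset Q$ of codimension two misses the
singular locus, and is a smooth projective surface. The Lefschetz
theorem for smooth quasi-projective varieties \cite[II.5.1]{GM} gives
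$\pi_1(X)=\pi_1(Q_{\mathrm{reg}})$.
\end{proof}

\section{Alexander invariants and jump loci}
\label{sec:alex}

\subsection{Reduction modulo two}

Let $\nu:G_1\to\Z^s$ be a homomorphism. Set $\Lambda=\Lambda_s$, and
let $\F$ be the field of fractions of $\F_2[\Z^s]$. Through $\nu$,
these are modules over $S$, $G$, $\Gamma$, $\ol\Gamma$ and $\pi$.

\begin{definition}
\label{def:adm}
We say that $\nu$ is {\em admissible} if $H_3(Y;\F)=0$, and $\nu$ is
non-trivial on $S$ and on the fundamental group of the normalization of
each component of $D$.
\end{definition}

\begin{lemma}
\label{lem:adm}
The canonical map $\nu:G_1\to H_1(G_1)/\mathrm{torsion}=\Z^n$ is
admissible. So is $\psi\circ\nu$, for all $\psi\in\Hom(\Z^n,\Z)$
outside finitely many hyperplanes.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lattice}\eqref{a3}, the restriction of $\nu$ to $G$
is induced by a finite map from $Y$ to an abelian variety. So it is
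non-trivial on every curve. By \cite[Theorem 1.1]{BSS}, a perverse
sheaf on a compact complex torus, with coefficients in any field, has
cohomology only in degree zero after a generic rank one twist. We apply
this to the direct image of $\ol\F_2[2]$. It shows that $H_3(Y;\F)=0$.

This vanishing amounts to the non-vanishing of certain minors, in the
cellular chain complex of $Y$ over $\F_2[\Z^n]$. A non-zero Laurent
polynomial stays non-zero under any $\psi$ which is injective on its
support. The second assertion follows.
\end{proof}

We now compare twisted homology in characteristic zero with homology
modulo $2$, in the spirit of~\cite{PS}.

\begin{proposition}
\label{prop:inj}
Let $\nu$ be admissible.
\begin{enumerate}
\item\label{f1} For $k\ge3$, the $\Lambda$--modules
$H_k(\Gamma,P;\Lambda_\eps)$ and $H_k(\Gamma;\Lambda)$ are torsion.
\item\label{f2} For $k\ge2$, the map
$H_k(\ol P;\Lambda_\eps)\to H_k(\ol\Gamma;\Lambda_\eps)$ is injective.
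\end{enumerate}
\end{proposition}

\begin{proof}
Part~\eqref{f1}. We keep the notation from the proof of
Theorem~\ref{thm:fill}, and set $U=T_R/S'\subset Y$. Triangulate $Y$
so that $U$ and $D$ are subcomplexes. The spaces $\XX$ and $A_j$ are
contractible, and all cell stabilizers are finite. So
$H_*(\Gamma,P;\Lambda_\eps)$ is computed by the equivariant chains of
the pair $(\XX,\bigcup A_j)$. Cells lying over $D$ contribute nothing,
since they are fixed by odd elements. Hence
\[
H_*(\Gamma,P;\Lambda_\eps)=H_*(E_\bullet\otimes\Q)\,,
\]
where $E_\bullet$ is the chain complex of $\XX$ relative to the
preimage of $U\cup D$, tensored over $\Gamma$ with $\Z[\Z^s]_\eps$.
This is a finite complex of free $\Z[\Z^s]$--modules. Modulo $2$ the
sign disappears, and
\[
E_\bullet\otimes\F_2=C_\bullet(Y,U\cup D;\F_2[\Z^s])\,.
\]
Ranks of matrices can only drop under reduction. Therefore
\begin{equation}
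\label{eq:mod2}
\rank_\Lambda H_k(\Gamma,P;\Lambda_\eps)\le
\dim_\F H_k(Y,U\cup D;\F)\,.
\end{equation}

A non-trivial rank one local system on a closed connected oriented
manifold has no top homology. Thus $H_k(Y;\F)=0$ for $k\ge3$. Also
$H_2(U;\F)=0$, since $U\simeq H_0/S'$. The preimage of $D\cap U$ in the
normalization $\widetilde D$ is a disjoint union of discs, so
\[
H_2(U\cup D,U;\F)=H_2(\widetilde D;\F)=0\,.
\]
It follows that $H_{\ge2}(U\cup D;\F)=0$, and the right-hand side
of~\eqref{eq:mod2} vanishes for $k\ge3$. In the same way,
$H_k(\Gamma;\Lambda)=H_k(Y;\Lambda)$ has rank at most
$\dim_\F H_k(Y;\F)=0$.

Part~\eqref{f2}. By Lemma~\ref{lem:cox}, $H_*(P;\Lambda_\eps)$ is the
homology of a surface relative to a graph. It is computed by a free
complex concentrated in degrees at most two. So
$H_k(P;\Lambda_\eps)=0$ for $k\ge3$, and $H_2(P;\Lambda_\eps)$ is
torsion-free. By Part~\eqref{f1}, the boundary map
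$H_3(\Gamma,P;\Lambda_\eps)\to H_2(P;\Lambda_\eps)$ must be zero. Hence
$H_k(P;\Lambda_\eps)\to H_k(\Gamma;\Lambda_\eps)$ is injective, for all
$k\ge2$. Our assertion now follows from the Mayer--Vietoris sequence
of~\eqref{eq:push},
\[
H_k(P;\Lambda_\eps)\longrightarrow
H_k(\Gamma;\Lambda_\eps)\oplus H_k(\ol P;\Lambda_\eps)\longrightarrow
H_k(\ol\Gamma;\Lambda_\eps)\,.\qedhere
\]
\end{proof}

\subsection{Realization of modules}

It remains to choose the complex $K$. We use the same kind of cell
attachment as in~\cite{S2} and~\cite{W1}.

\begin{theorem}
\label{thm:main}
Let $k\ge2$ and $r\ge1$, and let $A$ be a finitely generated
$\Lambda_r$--module. There are a smooth complex projective surface,
whose fundamental group $\pi$ is of type $F_\infty$, an integer
$n\ge r$, and a homomorphism $\nu:\pi\to\Z^n$ with finite cokernel,
with the following properties.
\begin{enumerate}
\item\label{g1} The $\Lambda_n$--module
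$A\otimes_{\Lambda_r}\Lambda_n$ embeds into $H_k(\pi;\Lambda_n)$.
\item\label{g2} Let $\psi\in\Hom(\Z^n,\Z)$ lie outside a certain finite
union of hyperplanes. Then $A\otimes_{\Lambda_r}\Lambda_1$ embeds into
$H_k(\pi;\Lambda_1)$, where the change of rings and the coefficients
are defined by $\psi$ and $\psi\circ\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a presentation matrix for $A$, with entries in $\Z[\Z^r]$. Lift
it to the group ring of the free group on $r$ generators, replacing
each monomial by a single word. Let $K_0$ be a wedge of $r$ circles.
Wedge on one $(k-1)$--sphere for each generator of $A$, and attach one
$k$--cell for each relation, according to the lifted matrix. (For
$k=2$, the attaching maps are the corresponding products of conjugates
of powers of the new circles.) The resulting complex $K$ retracts onto
$K_0$, by collapsing the new spheres and extending over the new cells.

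Map $K$ to $C$ through $K_0$, sending the $r$ circles to the elements
$a_1,\dots,a_r$ from Lemma~\ref{lem:lattice}\eqref{a4}. Replace $K$ by
a homotopy equivalent finite flag complex, and perform the
constructions of Sections~\ref{sec:arr} and~\ref{sec:fill}. We obtain
a group $\pi$ of type $F_\infty$, which is projective by
Proposition~\ref{prop:proj}, and which maps onto a subgroup of finite
index of $G_1$.

Take any admissible homomorphism $\nu:G_1\to\Z^s$, and define
$\Lambda_r\to\Lambda$ by $t_i\mapsto\nu(a_i)$. The relative chain
complex of $(K,K_0)$ over $\Lambda$ is given by the presentation
matrix. Using the retraction, we get
\[
A\otimes_{\Lambda_r}\Lambda\cong
\ker\{H_{k-1}(K;\Lambda)\to H_{k-1}(K_0;\Lambda)\}\,.
\]
On the other hand, $H_k(C;\Lambda)=0$, so
\[
H_k(C,K;\Lambda)=
\ker\{H_{k-1}(K;\Lambda)\to H_{k-1}(C;\Lambda)\}\,,
\]
and this contains the preceding kernel. The pair $(H_0/S',L/S')$ is a
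finite cover of $(C,K)$. The transfer, Lemma~\ref{lem:cox} and
Proposition~\ref{prop:inj}\eqref{f2} give embeddings
\[
A\otimes_{\Lambda_r}\Lambda\hookrightarrow H_k(C,K;\Lambda)
\hookrightarrow H_k(\ol P;\Lambda_\eps)
\hookrightarrow H_k(\ol\Gamma;\Lambda_\eps)\,.
\]
By Shapiro's lemma,
\begin{equation}
\label{eq:shapiro}
H_k(\pi;\Lambda)=H_k(\ol\Gamma;\Lambda)\oplus
H_k(\ol\Gamma;\Lambda_\eps)\,.
\end{equation}
Both parts of the Theorem now follow from Lemma~\ref{lem:adm}.
\end{proof}

\subsection{Jump loci and monodromy}

The homomorphism $\nu$ induces a morphism of algebraic groups with
finite kernel, $\nu^*:(\C^*)^n\to\Hom(\pi,\C^*)$.

\begin{corollary}
\label{cor:jump}
Let $k\ge2$, and let $f\in\Lambda_r$ be neither zero nor a unit. There
are $\pi$ and $\nu$ as in Theorem~\ref{thm:main}, and $d\ge1$, such
that the hypersurface
\[
\{f=0\}\times(\C^*)^{n-r}
\]
is a union of irreducible components of
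$(\nu^*)^{-1}\bigl(\V^k_d(\pi)\bigr)$. If $k\ge3$, one may take $d=1$.
\end{corollary}

\begin{proof}
We may assume that $f$ has integer coefficients. Apply the Theorem to
$A=\Lambda_r/(f)$, with its obvious presentation, and set
$d=1+\rank H_k(\pi;\Lambda_n)$. Then $(\nu^*)^{-1}(\V^k_d(\pi))$ is a
proper closed subset of $(\C^*)^n$.

Localize $\C[\Z^n]$ at the generic point of a component of the
hypersurface. We get a discrete valuation ring, over which the $k$-th
homology of $\pi$ has rank $d-1$ and non-zero torsion. By the universal
coefficient theorem, the $k$-th homology over the residue field has
dimension at least $d$. So the component lies in our proper closed
subset. Having codimension one, it is a component of this subset.

Now let $k\ge3$. We must show that both summands
in~\eqref{eq:shapiro} are torsion. By~\eqref{eq:push} and
Lemma~\ref{lem:cox}, $H_k(\ol\Gamma;\Lambda)=H_k(\Gamma;\Lambda)$ and
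$H_k(\ol\Gamma,\ol P;\Lambda_\eps)=H_k(\Gamma,P;\Lambda_\eps)$. Both
are torsion, by Proposition~\ref{prop:inj}\eqref{f1}. It remains to
look at
\[
H_k(\ol P;\Lambda_\eps)=H_{k-1}(L/S';\Lambda)\,.
\]
If $f=\sum c_at^a$, this is the cokernel of a square matrix
$\sum c_at^aM_a$, where the $M_a$ are permutation matrices of size
$[S:S']$. Looking at a vertex of the Newton polytope of $f$, we see
that the determinant is not zero.
\end{proof}

\begin{example}
\label{ex:line}
Take $f=t_1+t_2-3$. The corresponding hypersurface is irreducible, is
not a translated subtorus, and contains no unitary point. The preimage
under $\nu^*$ of a finite union of translated subtori is again such a
union. Therefore $\V^k_d(\pi)$ is {\em not} a finite union of
translated subtori.

For $k=2$, the loci $\V^2_j(X)$ of the surface itself are all finite
unions of torsion translates of subtori. By~\eqref{eq:hopf}, the
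component $t_1+t_2=3$ is a locus where the rank of the twisted Hurewicz
map drops.
\end{example}

\begin{corollary}
\label{cor:mono}
For every $k\ge2$, there are a projective group $\pi$ of type
$F_\infty$ and an epimorphism $\chi:\pi\to\Z$, such that the generator
of $\Z$ has an eigenvalue of modulus different from $1$ on
$H_k(\ker\chi;\C)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}\eqref{g2} to $A=\Lambda_1/(t_1-2)$. Choose
$\psi$ so that its value $a$ on the first basis vector is not zero.
Then $H_k(\pi;\Q[t^{\pm1}])$ contains $\Q[t^{\pm1}]/(t^a-2)$. Write
$\psi\circ\nu=m\chi$, with $m\ge1$ and $\chi$ onto. As a module over
$\Q[t^{\pm m}]$, this homology group is a direct sum of $m$ copies of
$H_k(\ker\chi;\Q)$. So the deck transformation $t^m$ has the eigenvalue
$2^{m/a}$.
\end{proof}

\begin{remark}
By transfer, the embeddings from Theorem~\ref{thm:main} persist for all
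subgroups of finite index of $\pi$. Hence neither the structure theorem
nor the monodromy theorem can be recovered by passing to such a
subgroup.
\end{remark}

\end{document}
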